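\documentclass[12pt]{article}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem*{theorem:main}{Theorem~\ref{theorem:main}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\m}{\mathfrak{m}}

\begin{document}
\title{On closed manifolds that support partially hyperbolic diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $M$ be a closed manifold whose tangent bundle is a direct sum of subbundles of positive ranks $s$, $c$, and $u$. If $c\geq4$, then $M$ supports a partially hyperbolic diffeomorphism, isotopic to the identity, whose stable, center, and unstable bundles have these ranks. It follows that a closed manifold of dimension at least ten supports a partially hyperbolic diffeomorphism if and only if its tangent bundle is a sum of three nonzero subbundles.

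We also show that, in every dimension, the ranks of any splitting of the tangent bundle occur in a dominated splitting of a Morse--Smale diffeomorphism. In particular, the $3$-sphere has a diffeomorphism with a dominated splitting into three line bundles.
\end{abstract}

\section{Introduction}

Throughout, $M$ is a closed smooth manifold of dimension $n$, and diffeomorphisms are $C^\infty$. We use the pointwise definition of partial hyperbolicity, as in \cite{Parwani}.

\begin{definition}
A diffeomorphism $f$ of $M$ is \textit{partially hyperbolic} if there are a $Df$-invariant splitting $TM=E^s\oplus E^c\oplus E^u$ into nonzero subbundles and a Riemannian metric such that, for unit vectors $v^s,v^c,v^u$ in these bundles at the same point,
\[
\|Df v^s\|<\|Df v^c\|<\|Df v^u\| \quad\textrm{and}\quad \|Df v^s\|<1<\|Df v^u\|.
\]
\end{definition}

\begin{question}\label{question:main}
Which closed manifolds support partially hyperbolic diffeomorphisms?
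\end{question}

One obstruction is visible in the definition: the tangent bundle has to split. In dimension three there are many others. Brin, Burago, and Ivanov \cite{BBI,BI} excluded the sphere. Parwani \cite{Parwani} showed that the universal cover must be $\R^3$, and that the action on homology must be partially hyperbolic when the fundamental group is nilpotent. See \cite{HP,HP2} for later work. In higher dimensions the question, which is also raised in \cite{Wilkinson}, has been approached mainly through examples.

\subsection{Examples}

\begin{example}[Classical constructions]
Anosov diffeomorphisms, time-one maps of Anosov flows, and homogeneous systems give partially hyperbolic diffeomorphisms, as do skew products over them. In these examples the expansion comes from an algebraic or geometric structure on an infinite cover.
\end{example}

\begin{example}[Torus bundles]
Gogolev, Ontaneda, and Rodriguez Hertz \cite{GOR} found the first simply connected examples. They are principal torus bundles, and the expansion comes from an Anosov automorphism of the fiber. These authors ask whether $S^7$ supports a partially hyperbolic diffeomorphism.
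\end{example}

\begin{example}[Regluing]
New examples can be made from old ones by changing the map in a wandering region, provided that the bundles arriving from the past remain transverse to those arriving from the future \cite{RRU,BPP,BGHP}. We use this principle repeatedly.
\end{example}

\subsection{Statement of results}

We show that the visible obstruction is the only one once the center has dimension four.

\begin{theorem}\label{theorem:main}
Suppose that $TM$ is a direct sum of subbundles of ranks $s\geq1$, $c\geq4$, and $u\geq1$. Then $M$ supports a partially hyperbolic diffeomorphism, isotopic to the identity, with $\dim E^s=s$, $\dim E^c=c$, and $\dim E^u=u$.
\end{theorem}

The ranks $s$ and $u$ are arbitrary, and none of the subbundles needs to be orientable or to have a nonvanishing section. When $n\geq10$, one of any three summands has rank at least four. This answers Question~\ref{question:main} in those dimensions.

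\begin{corollary}\label{corollary:ten}
A closed manifold of dimension at least ten supports a partially hyperbolic diffeomorphism if and only if its tangent bundle is a direct sum of three nonzero subbundles.
\end{corollary}

The following cases of Theorem~\ref{theorem:main} are also immediate.

\begin{corollary}
\begin{enumerate}[\normalfont 1)]
\item If $n\geq6$, then $M$ supports a partially hyperbolic diffeomorphism with one-dimensional stable and unstable bundles if and only if it has two everywhere independent line fields.
\item If $M$ is parallelizable, $s,u\geq1$, and $s+u=n-4$, then $M$ supports a partially hyperbolic diffeomorphism with bundles of dimensions $s$, $4$, and $u$. This applies to $S^7$ and to all compact Lie groups of dimension at least six.
\item Any product of three closed manifolds of positive dimension, one of which has dimension at least four, supports a partially hyperbolic diffeomorphism. An example is $S^2\times S^4\times S^2$, which has no line field.
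\end{enumerate}
\end{corollary}

So the conclusions of \cite{Parwani} about the universal cover and the action on homology fail in every dimension $n\geq6$. The first step of our proof has no restriction on dimension. It shows that domination alone, without uniform expansion, has no obstruction beyond the splitting of $TM$, which was noted in \cite{AB}.

\begin{theorem}\label{theorem:dominated}
Suppose that $TM=E_1\oplus\dots\oplus E_r$. Then $M$ has a smooth Morse--Smale vector field, without closed orbits, whose time-one map has a dominated splitting into bundles of the same ranks, in the given order. The field can be chosen to be linear near each zero, with all eigenvalues having real part within $1/10$ of $\pm1$.
\end{theorem}

In particular, every closed orientable $3$-manifold supports a diffeomorphism with a dominated splitting into three line bundles.

\begin{remark}
Our examples are not transitive, and we do not claim that they are strongly (absolutely) partially hyperbolic or dynamically coherent. Theorem~\ref{theorem:main} says nothing about centers of dimension at most three.
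\end{remark}

Here is the plan. Section~\ref{section:criterion} recalls a criterion for domination. In Section~\ref{section:dominated} we prove Theorem~\ref{theorem:dominated} with an explicit flow on a triangulation. The resulting map fails to be partially hyperbolic only because $E^u$ is not expanded, or $E^s$ is not contracted, at finitely many fixed points. Section~\ref{section:shears} constructs diffeomorphisms that are $C^0$-close to the identity and expand a cone field of any dimension, using only four further directions. In Section~\ref{section:sink} they replace a sink by a partially hyperbolic attractor. Section~\ref{section:main} removes the offending fixed points one at a time, and Section~\ref{section:questions} lists some questions.

Several tools are borrowed. The general position argument is Thurston's jiggling \cite{Thurston} (see also \cite{FPT}). The coordinates that linearize our flow are the Legendre coordinates of the logarithmic barrier \cite{BL}, and the bound in Lemma~\ref{lemma:P} is a version of the bound on scaled projections in \cite{Stewart}. Section~\ref{section:shears} is inspired by the twists of Nash \cite{Nash} and by convex integration \cite{Gromov}.

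\section{A criterion for domination}\label{section:criterion}

Write $\m(A)=\|A^{-1}\|^{-1}$. A diffeomorphism $f$ is \textit{dominated at index $p$} on a compact invariant set if there is an invariant splitting $E\oplus F$ over that set, with $\dim E=p$, such that $\|Df^k|_{F(x)}\|\leq\frac12\m(Df^k|_{E(x)})$ for some $k$ and all $x$. This property is $C^1$-open and is equivalent to the existence of a strictly invariant cone field. The splittings at different indices are nested. See \cite[Appendix B]{BDV}. By \cite{Gourmelon}, $f$ is partially hyperbolic if it is dominated on $M$ at indices $u$ and $u+c$, the top bundle is uniformly expanded, and the bottom bundle is uniformly contracted.

Suppose that $f$ is dominated at index $p$ on a compact invariant set $R$. If the backward orbit of $x$ approaches $R$, there is a unique $p$-plane $E(x)$ whose backward iterates approach $E|_R$. We call it the \textit{past plane}. The \textit{future plane} $F(x)$, of dimension $n-p$, is defined symmetrically. If $R$ is a repeller, the past planes form a continuous field on its basin.

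\begin{lemma}\label{lemma:criterion}
Let $K\supset R$ be a compact invariant set, all of whose orbits approach $R$ in both directions of time. If $E(x)\cap F(x)=0$ for every $x\in K$, then $f$ is dominated at index $p$ on $K$. If moreover $E$ is uniformly expanded on $R$, then it is uniformly expanded on $K$.
\end{lemma}
\begin{proof}
Using an adapted metric, choose a positive continuous function $\rho$ with $\|Df|_F\|<\rho<\m(Df|_E)$ on $R$. For the cocycle $Df/\rho$, the planes $F(x)$ and $E(x)$ consist of the vectors with bounded forward and backward orbits, respectively. So no nonzero vector has a bounded orbit. By a theorem of Sacker and Sell \cite{SS} and Selgrade \cite{Selgrade}, for such a cocycle over a compact base the vectors with bounded forward orbit form a closed set on which the contraction is uniform, and likewise in backward time. This gives domination. Under the last hypothesis each $x\in K$ has $\m(Df^k|_{E(x)})>2$ for some $k>0$, and compactness finishes the proof.
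\end{proof}

\section{Morse--Smale flows with dominated splittings}\label{section:dominated}

In this section we prove Theorem~\ref{theorem:dominated}. The letter $F$ denotes any one of the nested bundles $E_j\oplus\dots\oplus E_r$ with $j\geq2$, and $p$ denotes its codimension.

\subsection{Triangulations}

Embed $M$ in a Euclidean space and subdivide a smooth triangulation by the standard subdivision, which produces simplices of finitely many shapes and of size about $\ell$. Replace each simplex by the affine simplex with the same vertices, and project it back to $M$. For small $\ell$ this is again a triangulation. It remains one if the vertices are moved by at most $\epsilon_0\ell$, for a fixed small $\epsilon_0$ (see \cite{Whitney} and \cite[\S\S8--9]{Munkres}).

Move the vertices one at a time. In normal coordinates at the current vertex, consider the affine subspaces spanned by the direction $F$ and at most $p$ neighboring vertices that have already been placed. These are proper subspaces, and their number is bounded. So the vertex can be placed at distance at least $\epsilon_1\ell$ from all of them, for every $F$, with $\epsilon_1>0$ independent of $\ell$.

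Now take any sequence $\ell\to0$ and any base points, and rescale normal coordinates at the base points by $1/\ell$. Along a subsequence, the triangulations converge, in the $C^2$ sense on each simplex, to an affine triangulation of $\R^n$. Each $F$ converges to a constant subspace, and
\begin{equation}\label{equation:general}
T\tau\cap F=0 \ \textrm{ if } \dim\tau\leq p, \qquad T\tau+F=\R^n \ \textrm{ if } \dim\tau\geq p,
\end{equation}
where $T\tau$ is the direction space of the simplex $\tau$. Distances and limits below always refer to these rescaled coordinates.

\subsection{The model flow}

Work first on a limiting triangulation of $\R^n$. Let $t=(t_v)$ be the barycentric coordinates, and let $\xi$ be a linear functional. Define Lipschitz vector fields, tangent to all simplices, by
\[
Z:\ \dot t_v=\frac{t_v^2}{|t|^2}-t_v, \qquad
X_\xi=\frac1{|t|^2}\sum_{\{v,w\}}t_v^2t_w^2\,\xi(v-w)\,(v-w).
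\]
The numbers $-1/t_v$, taken modulo a common additive constant, identify an open $k$-simplex $\tau$ with $\R^k$. In these coordinates $Z$ is the radial field and $X_\xi$ is the constant field $(\xi(v))_v$. So every orbit in $\tau$ comes from the barycenter $b_\tau$. By the Cauchy--Schwarz inequality, $|t|^2$ strictly increases along orbits except at barycenters.

Let $x$ lie in the open simplex $\tau$, and let $A$ be a convex combination of limits of $DZ$ at $x$. Since $t_v^2$ vanishes to second order on $\tau$ when $v\notin\tau$,
\begin{equation}\label{equation:inclusion}
A|_{T\tau}=D(Z|_\tau) \qquad\textrm{and}\qquad (A+I)\R^n\subset T\tau.
\end{equation}
At $b_\tau$ we have $A|_{T\tau}=I$. A \textit{limit solution} is an orbit $x(\cdot)$ of $Z$, together with a $p$-plane transported by a linear equation whose bounded measurable matrix satisfies \eqref{equation:inclusion} along the orbit.

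If $\dim\tau\geq p$, put $P(x)=\{X_\xi(x):\xi|_F=0\}$. By \eqref{equation:general} this is a $p$-plane in $T\tau$. Define a set of planes $\PP$ as follows. Its fiber $\PP_x$ is $\{P(x)\}$ if $\dim\tau\geq p$. Otherwise $\PP_x$ consists of all $p$-planes that contain $T\tau$ and are transverse to $F$.

\begin{lemma}\label{lemma:P}
The set $\PP$ is invariant under limit solutions. As $x\to x_0$, the planes $P(x)$ accumulate only on $\PP_{x_0}$.
\end{lemma}
\begin{proof}
The field $P$ is constant in the coordinates above, so it is invariant. By \eqref{equation:inclusion}, a plane that contains $T\tau$ does not move.

Let $\Xi=\xi_1\wedge\dots\wedge\xi_p$, where the $\xi_i$ are a basis of the annihilator of $F$. Expanding the product gives
\[
X_{\xi_1}\wedge\dots\wedge X_{\xi_p}=\sum_I c_I\,\Xi(e_I)\,e_I ,
\]
where $c_I\geq0$ and $e_I$ runs over exterior products of $p$ edges. Near $x_0$ the numbers $\Xi(e_I)$ take finitely many values. So the norm of this $p$-vector is at most a constant times $\sum c_I\Xi(e_I)^2$, which is the value of $\Xi$ on it. Hence $P(x)$ is uniformly transverse to $F$.

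If $x_0$ lies in an open simplex $\tau$ of dimension less than $p$, then the vectors $X_\xi(x_0)$ with $\xi|_F=0$ fill $T\tau$, by \eqref{equation:general}. So every limit of $P(x)$ contains $T\tau$. At other points $P$ is continuous.
\end{proof}

\subsection{The smooth flow}

The formula for $Z$ also defines a Lipschitz field on $M$. Mollify it at a scale much smaller than $\ell$. Let $\epsilon\to0$ bound the rescaled radius of mollification and all errors due to curvature and to the partition of unity. Put $\eta=\sqrt\epsilon$.

At each barycenter, write the tangent space as $T\tau\oplus T\tau^\perp$, and change the inner product on $T\tau$ so that $\tau$ becomes regular. Let $F^\tau$ be the sum of $F\cap T\tau$ and the projection of $F$ to $T\tau^\perp$, and let $E^\tau$ be its orthogonal complement. If $\dim\tau\geq p$, then $E^\tau=P(b_\tau)\subset T\tau$. If $\dim\tau\leq p$, then $E^\tau\supset T\tau$.

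Let $B_\tau$ be minus the sum of the orthogonal projections onto the nested spaces $F^\tau$. Add $\eta B_\tau(x-b_\tau)$ to the mollified field near $b_\tau$, with a cutoff of fixed radius, and call the result $Z_\ell$. On a ball about $b_\tau$ of small fixed radius $r_0$,
\begin{equation}\label{equation:local}
DZ_\ell=\begin{pmatrix}D_1&S\\0&D_2\end{pmatrix}+O(|x-b_\tau|+\epsilon),
\qquad
D=\begin{pmatrix}D_1&0\\0&D_2\end{pmatrix}=\begin{pmatrix}I&0\\0&-I\end{pmatrix}+\eta B_\tau,
\end{equation}
where $S=S(x)$ is bounded. The matrix $D$ is symmetric, and its eigenvalues on $E^\tau$ exceed those on $F^\tau$ by at least $\eta$.

In a norm that gives $T\tau^\perp$ a large weight, \eqref{equation:local} is uniformly hyperbolic. So the ball contains a single zero $z_\tau=b_\tau+O(\epsilon)$, which is hyperbolic and is the only invariant set in the ball. Along an orbit segment in the ball, defined for $t_0\leq t\leq t_1$,
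\begin{equation}\label{equation:decay}
|x(t)-z_\tau|\leq C e^{-(t-t_0)/2}|x(t_0)-z_\tau|+Ce^{-(t_1-t)/2}|x(t_1)-z_\tau|.
\end{equation}
Outside small balls about the barycenters, the time-one map increases the sum of the squares of the barycentric coordinates by a definite amount. Hence, for small $\ell$, the chain recurrent set of $Z_\ell$ consists of the zeros. Since $\epsilon/\eta\to0$, the flow is dominated at index $p$ at each zero, and the dominating plane tends to $E^\tau$.

\begin{lemma}\label{lemma:passage}
For each compact set $\mathcal K\subset\PP_{b_\tau}$ there is a compact set $\mathcal K'\subset\PP_{b_\tau}$ with the following property. Let $\delta>0$, and let $r$ and then $\ell$ be small. A plane that starts within $r$ of $\mathcal K$, and is transported along an orbit segment of $Z_\ell$ in the $r$-ball about $b_\tau$, stays within $\delta$ of $\mathcal K'$. If the segment is infinite in forward time, the plane is transverse to the future plane.
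\end{lemma}
\begin{proof}
The equation $Y'=D_1Y-YD_2+S$ has a uniformly bounded solution along the segment, obtained by integrating backward. The change of frame $\left(\begin{smallmatrix}I&Y\\0&I\end{smallmatrix}\right)$ fixes every plane in $\PP_{b_\tau}$. It turns the variational equation into $v'=(D+O(\sigma))v$, where $\sigma=|x(t)-z_\tau|+\epsilon$.

In the new frame, write the plane as the graph of $\Gamma\colon E^\tau\to F^\tau$. Then
\[
|\Gamma|'\leq-\eta|\Gamma|+C\sigma(1+|\Gamma|)^2 .
\]
By \eqref{equation:decay}, the integral of $|x(t)-z_\tau|$ is $O(r)$. So $|\Gamma|$ increases by at most $C'(r+\epsilon/\eta)$, where $C'$ depends on $\mathcal K$. If $\dim\tau\geq p$, then $\PP_{b_\tau}$ is given by $\Gamma=0$, and the first claim follows. Otherwise $\PP_{b_\tau}$ is given by $\Gamma|_{T\tau}=0$, and this restriction satisfies the same inequality with $-1$ in place of $-\eta$.

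Finally, the vectors of the future plane approach the dominated space at $z_\tau$. In the new frame that space is within $O(\epsilon/\eta)$ of $F^\tau$. So these vectors do not lie in a graph of bounded slope.
\end{proof}

As $\ell\to0$, orbits of $Z_\ell$ with transported planes converge along subsequences, uniformly on bounded time intervals, to limit solutions.

\begin{lemma}\label{lemma:limit}
If $x_\ell\to x$ and the past planes of $Z_\ell$ at $x_\ell$ converge to $P$, then $P\in\PP_x$.
\end{lemma}
\begin{proof}
We use downward induction on the dimension of the open simplex $\tau$ containing $x$. Let $(x(t),P(t))$, $t\leq0$, be a limit of the backward orbits with their past planes. Then $x(t)\to b_\tau$ as $t\to-\infty$. We claim that $P(t)$ approaches a compact subset of $\PP_{b_\tau}$.

If the backward orbits of $x_\ell$ stay in the $r_0$-ball about $b_\tau$ once they have reached it, apply Lemma~\ref{lemma:passage} with $\mathcal K=\{E^\tau\}$. Otherwise the orbits entered that ball at points $y_\ell\to y$ and spent longer and longer times in it. The forward $Z$-orbit of $y$ then tends to $b_\tau$, so $y$ lies in a simplex of higher dimension that has $\tau$ as a face. By induction and Lemma~\ref{lemma:P}, the limiting planes along this forward orbit lie in $\PP$ and accumulate on a compact set $\mathcal K\subset\PP_{b_\tau}$. Now \eqref{equation:decay} and Lemma~\ref{lemma:passage}, applied with arbitrarily small $r$, prove the claim.

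Along $x(t)$ the invariant space $T\tau$ dominates the quotient $\R^n/T\tau$, since the rates tend to $1$ and $-1$ as $t\to-\infty$. If $\dim\tau\geq p$, the claim therefore forces $P(t)\subset T\tau$. Then $P(t)$ and $P(x(t))$ are both constant in the linearizing coordinates and have the same limit, so they agree. If $\dim\tau<p$, the claim forces $P(t)\supset T\tau$. Then $P(t)$ is constant, and hence transverse to $F$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:dominated}]
Suppose that, for a sequence $\ell\to0$, the past and future planes at some index $p$ intersect along an orbit of $Z_\ell$. The orbit is not a zero, and it converges to some $z_\tau$. Center the rescaled coordinates at $b_\tau$, and let $y_\ell\to y$ be the points of last entry into the $r_0$-ball. By Lemmas~\ref{lemma:limit} and~\ref{lemma:P}, the limiting past planes along the forward orbit of $y$ accumulate on a compact subset of $\PP_{b_\tau}$. Lemma~\ref{lemma:passage} then shows that the past plane is transverse to the future plane for small $\ell$, a contradiction.

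So Lemma~\ref{lemma:criterion} gives domination at all the required indices. A $C^1$-small perturbation makes the field linear near its zeros. A further one, given by the Kupka--Smale theorem \cite{PdM}, makes it Morse--Smale. Domination persists.
\end{proof}

\section{Cone fields and fast shears}\label{section:shears}

Fix $m\geq1$ and $d\geq m+4$. We work on $\R^D=\R^d\times\R^{D-d}$. We write $y$ for the first coordinate and extend covectors on $\R^d$ by zero. The maps in this section depend on a small parameter $\eta$, which is always chosen last. The symbol $o(1)$ denotes a quantity that tends to zero with $\eta$, uniformly on compact sets.

\subsection{Waves}

Let $K=2^D$, and let $\mathbb S$ be the unit sphere in $\mathbb C^K$. For a function on the unit sphere of a complex vector space, a dot denotes the derivative along the Hopf circles $t\mapsto e^{it}\psi$.

\begin{definition}
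A \textit{wave} for a continuous covector field $\xi$ is a family of smooth maps $\Omega=\Omega^\eta\colon\R^D\to\mathbb S$ with $\eta\,d\Omega=i\Omega\,\xi+o(1)$.
\end{definition}

Every $\xi$ has a wave. Choose functions $\rho_\nu$ with $\sum\rho_\nu^2=1$ and $|d\rho_\nu|=O(\eta^{-1/2})$, supported in cubes of size $\sqrt\eta$ centered at lattice points $x_\nu$. Divide them into $K$ classes, each having disjoint supports. For the $l$th coordinate of $\Omega$, take the sum over the $l$th class of $\rho_\nu(x)\exp\big(i\,\xi(x_\nu)(x-x_\nu)/\eta\big)$.

If $\Omega$ is a wave for $\xi$ and $v$ is bounded, then $\Omega(x+\eta v)=e^{i\xi(v)}\Omega(x)+o(1)$. If $f$ is a fixed diffeomorphism, then $\Omega\circ f^{-1}$ is a wave for $f_*\xi$.

For $1\leq j\leq m$, define $\varphi_j(\psi)=\sum_{l=1}^K\mathrm{Re}\,\psi_l^{\,jK+l}$ on $\mathbb S$. On any Hopf circle these are nonzero trigonometric polynomials with disjoint sets of positive frequencies. So $1,\varphi_1,\dots,\varphi_m$ are linearly independent on every arc of every Hopf circle.

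\subsection{Cones}

Write a coframe of $\R^d$ as
\[
e=(\zeta_1,\dots,\zeta_m,\ \omega,\ \xi_1,\xi_2,\xi_3,\ \dots),
\]
and use the norm in which it is orthonormal. Let $V(e)$ be the $m$-plane on which all covectors except the $\zeta_j$ vanish. Put
\[
e^*=(\zeta_1+\omega,\dots,\zeta_m+\omega,\ -\omega,\ \xi_2,\xi_3,\xi_1,\ \dots).
\]
Then $V(e^*)=V(e)$, and the operation $*$ has order six.

Given a coframe field $e$ and a map $\Omega$ to $\mathbb S$, define $\alpha=(\alpha^1,\dots,\alpha^m)$ and a cone by
\[
\alpha^j=\zeta_j+\varphi_j(\Omega)\,\xi_1,\qquad
\C_C(e,\Omega)=\{v\in\R^d:\ \xi_1(v)^2+\epsilon^2|v|^2\leq C^2|\alpha(v)|^2\}.
\]
The constant $\epsilon<1$ is fixed in the next lemma. The $m$-planes in the cone form a convex set of graphs over $V(e)$, and this set contains $V(e)$ when $C\geq1$. Given a second map $\Omega'$, we write $\alpha^*$ for the forms defined by $(e^*,\Omega')$. Thus $\alpha^{*j}=\zeta_j+\omega+\varphi_j(\Omega')\xi_2$.

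\begin{lemma}\label{lemma:transfer}
There are constants $C>2$ and $\epsilon,\Delta>0$, depending only on $m$, $d$, and $D$, with the following property. Let $e$ be a smooth coframe field. Let $\Omega$ be a wave for a field of covectors on $\R^d$ that is within $\Delta$ of $\xi_2$, and let $\Omega'$ be a wave for $\xi_3$. Let $\chi,\nu\colon\R^D\to[0,1]$ be smooth and compactly supported, with $\chi=1$ on the support of $\nu$.

Then for small $\eta$ there is a diffeomorphism $h$, supported in the support of $\chi$, that changes only $y$, by $O(\eta)$. Its derivative is $\mathrm{diag}(H,I)+o(1)$, where $H^{\pm1}$ are bounded in the norm of $e$ by a constant depending only on $m$, $d$, and $D$. Moreover:
\begin{enumerate}[\normalfont a)]
\item At points where $\nu=1$, $H$ maps $\C_{2C}(e,\Omega)$ into $\C_C(e^*,\Omega')$, and $|\alpha^*(Hv)|\geq4|\alpha(v)|$ on the first cone.
\item At every point, $H$ maps the vectors within angle $\Delta$ of $V(e)$ into $\C_C(e^*,\Omega')$.
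\end{enumerate}
\end{lemma}

\begin{proof}
We first assume that $\Omega$ is a wave for $\xi_2$ itself, and we omit terms that are $o(1)$. The map will be $h=h_m\circ\dots\circ h_1$. It depends on constants that are chosen in the order
\[
\kappa_1,\kappa_1',\ \dots,\ \kappa_m,\kappa_m',\ C,\ \delta,\ \epsilon,\ N,\ \Delta.
\]
Constants in $O(\cdot)$ may depend on the $\kappa_j$ and $\kappa_j'$ but not on later choices. The symbol $C_\delta$ denotes constants that may also depend on $\delta$. Put $\lambda=N\nu$.

\medskip\noindent\textit{Step 1: the phases.}
Choose smooth functions $\mu_k$ on $\R$, supported in $(k\delta-\delta,k\delta+\delta)$, with $\sum_k\mu_k^2=1$. Let $\Phi_{jk}$ be a wave for $\lambda(\zeta_j+k\delta\,\xi_1)$. Define a map to the unit sphere of $\mathbb C^{2K}$ by
\[
\Psi_j=\Big(\sum_{k\ \mathrm{even}}\mu_k(\varphi_j(\Omega))\Phi_{jk},\ \sum_{k\ \mathrm{odd}}\mu_k(\varphi_j(\Omega))\Phi_{jk}\Big).
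\]
Then
\begin{equation}\label{equation:phase}
\big|\eta\,d\Psi_j(v)-i\lambda\,\alpha^j(v)\Psi_j\big|\leq\lambda\delta|\xi_1(v)|+C_\delta|\xi_2(v)|.
\end{equation}

\medskip\noindent\textit{Step 2: the shears.}
Let $W_j$ be the common kernel of $\zeta_j,\dots,\zeta_m,\xi_1$ and the covectors after $\xi_3$. These spaces increase with $j$. The covectors $\zeta_1+\omega,\dots,\zeta_j+\omega,\xi_2,\xi_3$ are coordinates on $W_j$. Let $\partial_3$ be the vector dual to $\xi_3$ in the coframe $e$.

The function $\varphi_0(\Psi)=\sum_{l=1}^{2K}\mathrm{Re}\,\Psi_l^{\,l}$ is nonconstant on every Hopf circle. We claim that, for any $\kappa_j>0$, there is a smooth function $U_j(\psi,\Psi)$ with values in $W_j\cap\ker\xi_3$ such that
\begin{equation}\label{equation:gain}
(\zeta_i+\omega)(\dot U_j)+\varphi_i\big(e^{\sqrt{-1}\,\kappa_j\varphi_0(\Psi)}\psi\big)\,\xi_2(\dot U_j)=\delta_{ij}\qquad(i\leq j).
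\end{equation}
Here the dot refers to $\Psi$, and $\delta_{ij}$ is the Kronecker symbol. Indeed, on each Hopf circle in $\Psi$, the coefficients of $\xi_2(\dot U_j)$ in \eqref{equation:gain} and the constant function are linearly independent. Inverting their Gram matrix gives a smooth function with mean zero whose product with the $i$th coefficient has mean $\delta_{ij}$. Take it as $\xi_2(\dot U_j)$. The values of $(\zeta_i+\omega)(\dot U_j)$ required by \eqref{equation:gain} then have mean zero as well. Taking primitives of mean zero gives $U_j$.

Now define
\[
h_j(x)=x+\eta\,\chi(x)\Big(\kappa_j\varphi_0(\Psi_j)\,\partial_3+\epsilon\kappa_j'\,U_j(\Omega',\Psi_j)\Big).
\]
For $w\in W_m$, write $w=\xi_3(w)\partial_3+\epsilon w'$ and put $\|w\|=|\xi_3(w)|+|w'|$. By \eqref{equation:phase},
\begin{equation}\label{equation:derivative}
Dh_j\,v=v+\chi\Big(\lambda\,\alpha^j(v)\,G_j+\epsilon\kappa_j'\,\xi_3(v)\,R_j+w_j(v)\Big).
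\end{equation}
Here $G_j=\kappa_j\dot\varphi_0\partial_3+\epsilon\kappa_j'\dot U_j$, and $R_j\in W_j\cap\ker\xi_3$ is the Hopf derivative of $U_j$ in $\psi$. The error $w_j(v)$ lies in $W_j$ and satisfies
\[
\|w_j(v)\|\leq O(\lambda\delta)|\xi_1(v)|+C_\delta|\xi_2(v)|.
\]

The map $Dh_j-I$ takes values in $W_j$. On $W_j$, with the norm $\|\cdot\|$, it is the sum of a bounded map with square zero and a map of norm $C_\delta\epsilon$. We choose $\epsilon$ so that $C_\delta\epsilon\leq\delta$ for all the constants $C_\delta$ that occur. For small $\delta$, $Dh_j$ is then invertible, with bounded inverse. A local diffeomorphism of $\R^D$ that is the identity outside a compact set is a diffeomorphism.

\medskip\noindent\textit{Step 3: the leading matrix.}
Assume that $\chi=1$. Let $\widetilde G_j$ be the image of $G_j$ under the successive maps $w\mapsto w+\epsilon\kappa_l'\xi_3(w)R_l$, for $l=j+1,\dots,m$. Put
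\[
T_{ij}=\epsilon^{-1}\alpha^{*i}(\widetilde G_j),
\]
where $\alpha^*$ is evaluated at the final point. The map $h_l$ multiplies $\Omega'$ by $e^{\sqrt{-1}\,\kappa_l\varphi_0(\Psi_l)}$. So $T$ is a continuous function on a product of spheres, independent of $\epsilon$ and $\delta$.

We can arrange that all eigenvalues of $T$ have positive real part. To see this, consider the analogous $j\times j$ matrix after the first $j$ shears. By \eqref{equation:gain}, its last column is $(0,\dots,0,\kappa_j')$. Its upper left block is the preceding matrix, changed by an amount that is small if first $\kappa_j$ and then $\kappa_j'$ is small. This gives the claim by induction. By compactness,
\begin{equation}\label{equation:T}
|T^{-1}|=O(1),\qquad |(I+tT)^{-1}|=O\big((1+t)^{-1}\big)\quad\textrm{for all } t\geq0.
\end{equation}

\medskip\noindent\textit{Step 4: the cones.}
Continue to assume that $\chi=1$. Let $v_j$ be the image of $v$ under the first $j$ shears. Then $v_j-v\in W_j$. So $\xi_1(v_j)=\xi_1(v)$, and $\zeta_l(v_j)=\zeta_l(v)$ for $l>j$. Also $|\xi_2(v_j-v)|\leq\epsilon\|v_j-v\|$. The shears change the value of $\Omega$ by $O(\epsilon)$, and therefore
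\[
\alpha^j(v_{j-1})=\alpha^j(v)+O(\epsilon)|\xi_1(v)|.
\]
Induction on $j$ in \eqref{equation:derivative} gives
\begin{equation}\label{equation:main}
\Big\|Hv-v-\lambda\sum_j\alpha^j(v)\widetilde G_j\Big\|
\leq O(\lambda\delta)\big(|\alpha(v)|+|\xi_1(v)|\big)+C_\delta\big(|\xi_2(v)|+|\xi_3(v)|\big).
\end{equation}
Note that $|\alpha^*(w)|+|\xi_2(w)|+\epsilon|w|=O(\epsilon\|w\|)$ for $w\in W_m$, since $\alpha^*(\partial_3)=0$.

For a), let $\lambda=N$ and $v\in\C_{2C}(e,\Omega)$. Suppose that $C\delta\leq1$. Up to terms bounded by $|\alpha(v)|$ times a constant independent of $N$,
\[
\alpha^*(Hv)=N\epsilon\big(T\alpha(v)+O(C\delta)|\alpha(v)|\big),\qquad
|\xi_2(Hv)|+\epsilon|Hv|=O(N\epsilon)|\alpha(v)|.
\]
For b), let $v\in V(e)$, and write $\zeta=(\zeta_1,\dots,\zeta_m)$. Then $\xi_1$, $\xi_2$, and $\xi_3$ vanish on $v$, and $\alpha(v)=\alpha^*(v)=\zeta(v)$. So for every $\lambda\geq0$,
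\[
\alpha^*(Hv)=(I+\lambda\epsilon T)\zeta(v)+O(\lambda\epsilon\delta)|v|,\qquad
|\xi_2(Hv)|+\epsilon|Hv|=O(1+\lambda\epsilon)|v|.
\]
Where $\chi<1$ we have $\lambda=0$, and \eqref{equation:derivative} gives $Hv=v$ for $v\in V(e)$.

Choose $C$ large, then $\delta$ small, then $\epsilon$ as above, and then $N$ large. By \eqref{equation:T}, in both cases $Hv$ lies in $\C_{C/2}(e^*,\Omega')$, and in case a) we have $|\alpha^*(Hv)|\geq8|\alpha(v)|$. All these estimates are uniform and have room to spare. So they survive if $\xi_2$ is replaced by a $\Delta$-close covector in the definition of $\Omega$, and $V(e)$ by its $\Delta$-neighborhood, when $\Delta$ is small.
\end{proof}

\section{Replacing a sink}\label{section:sink}

Let $L=(e^A,L_s)$ be a linear contraction of $\R^d\times\R^s$, with coordinates $x=(y,q)$, and let $\pi$ be the projection to $\R^d$. Let $V\subset\R^d$ be an $A$-invariant $m$-plane, where $d\geq m+4$. A flag $P\subset Q$ of dimensions $m$ and $d$ is \textit{regular} if $Q$ is transverse to $\R^s$.

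A \textit{loop} is a path $(P_r)_{r\in[0,1]}$ of fields of $m$-planes in $\R^d$, defined on $\R^{d+s}$ and equal to $V$ outside a fixed compact set, with $P_0=L_*P_1$. Loops will record the homotopy information needed in Section~\ref{section:main}.

\begin{proposition}\label{proposition:sink}
Let $(P^t\subset Q^t)$, $t\in[0,1]$, be a continuous path of continuous $L$-invariant fields of regular flags on $\R^{d+s}\setminus0$, ending at the constant flag $V\subset\R^d$. Then there is a smooth family of diffeomorphisms $g^t_r$, $r\in[0,1]$, equal to $L$ for $r=0$ and outside a compact set, with the following properties.
\begin{enumerate}[\normalfont 1)]
\item Every forward orbit of $g^t=g^t_1$ approaches a compact invariant set $\Lambda^t$. This set has a dominated splitting with dimensions $m$, $d-m$, $s$. The top bundle is uniformly expanded and the bottom bundle is uniformly contracted.
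\item The flags $P^t\subset Q^t$ near infinity extend to a continuous $g^t$-invariant field $\hat P^t\subset\hat Q^t$ on $\R^{d+s}$, which is the dominating flag on $\Lambda^t$. Its images under the maps $g^t_r$ are regular.
\item The loop $r\mapsto\pi\big((g^1_r)_*\hat P^1\big)$ is homotopic, through loops, to the constant loop $V$.
\end{enumerate}
\end{proposition}

\begin{proof}
We apply Lemma~\ref{lemma:transfer} with $q$, $t$, and $r$ as the additional coordinates. Choose a smooth function $\theta$ on $\R^{d+s}\setminus0$ with $\theta(Lx)=\theta(x)+1$, and set $\theta(0)=+\infty$.

\medskip\noindent\textit{Step 1: coframes.}
Fix a coframe $e_0$ with $V(e_0)=V$. The coframe field $\hat e^1(x)=(e^{\theta(x)A})_*e_0$ is $L$-invariant. By homotopy lifting over the compact manifold $(\R^{d+s}\setminus0)/L$, it is the end of a path of $L$-invariant coframe fields $\hat e^t$ with $V(\hat e^t)=\pi P^t$.

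Let $\beta\colon\R\to[0,1]$ be continuous, equal to $0$ on $(-\infty,-2]$ and to $1$ on $[-1,\infty)$. For $\tau\in[0,1]$, put $\sigma=\theta(x)+\tau-1$ and
\[
e(x,t,\tau)=\begin{cases}\hat e^{\,t+(1-t)\beta(\sigma)}(x)&\textrm{if }\sigma\leq0,\\ (e^{(1-\tau)A})_*e_0&\textrm{if }\sigma\geq0.\end{cases}
\]
This continuous family has the following properties:
\begin{enumerate}[(i)]
\item $e(\cdot,t,0)=L_*\,e(\cdot,t,1)$;
\item $e(x,t,1)=e_0$ where $\theta(x)\geq0$;
\item $V(e(x,t,\tau))=\pi P^t(x)$ where $\theta(x)\leq-2$, and everywhere if $t=1$.
\end{enumerate}

Take a large multiple $J$ of six. For $1\leq i\leq J$, let $e_i$ be a smooth approximation of the coframe field obtained by applying $*$ to $e(\cdot,\cdot,i/J)$ a total of $i-1$ times. On the compact region $\theta\geq-6$, we can make $e_{i+1}$ as close as we wish to $e_i^*$, and $e_1$ as close as we wish to $L_*e_J^*$. Let $\Omega_i$ be a wave for the covector $\xi_3$ of $e_i$.

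\medskip\noindent\textit{Step 2: the maps.}
Let $\Theta$ be a diffeomorphism that preserves $y$, scales $q$ by a factor at most one, and is supported in a small ball inside $\{\theta>0\}$. We require that $\Theta(y,q)=(y,\mu q)$ on a smaller ball $U$. Both balls are taken in a product norm contracted by $L$, and they are independent of the small number $\mu$. By (ii), $e_1$ is still close to $(L\Theta)_*e_J^*$, whatever $\mu$ is. Put $\Omega_0=\Omega_J\circ(L\Theta)^{-1}$.

Let $\hat u\colon\R^{d+s}\to[0,1]$ be smooth, equal to $0$ where $\theta\leq-4$ and to $1$ where $\theta\geq-7/2$. Choose $\chi_i$ and $\nu_i$ as functions of $r\hat u(x)$, equal to $0$ near $0$ and to $1$ near $1$. We require that $\chi_i=1$ on the support of $\nu_i$, and that $\nu_{i+1}=1$ on the support of $\chi_i$. Let $h_i$ be given by Lemma~\ref{lemma:transfer} for the data $e_i,\Omega_{i-1},\Omega_i,\chi_i,\nu_i$.

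The isotopy $g^t_r$ consists of an isotopy from $L$ to $L\Theta$ that changes only $q$, followed by
\[
h_J\circ\dots\circ h_1\circ L\circ\Theta,\qquad 0\leq r\leq1.
\]
Let $G_r$ be the $y$-block of its derivative. The maps $G_r^{\pm1}$ are bounded independently of $\mu$ and $\eta$. Choose $\mu$ so that $\mu\|L_s\|<\frac12\min(1,\m(G_1))$ on $U$, and finally take $\eta$ small.

\medskip\noindent\textit{Step 3: invariant cones.}
Put $\C=\C_{3C/2}(e_J^*,\Omega_J)$. If $\theta(x)\geq-22/5$, then every $\nu_i$ equals one near $L\Theta x$ when $r=1$. By part a) of Lemma~\ref{lemma:transfer}, applied $J$ times, $G_1$ maps $\C$ strictly into itself there and multiplies $|\alpha|$ by at least two.

If $\theta(x)<-22/5$, then the past of $x$ has not been modified, so the flag at $x$ is the given one. If $Lx$ lies in the support of some $\chi_i$, take the least such $i$. By (iii), the plane $\pi P^t(Lx)$ is within $\Delta$ of $V(e_i)$. Part b) puts its image in the output cone of $h_i$, and part a) applies to all the later maps. If there is no such $i$, the plane already lies in $\C$. So the projections of the incoming planes enter $\C$.

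Up to $o(1)$, the derivative of $g^t_r$ preserves $\R^s$ and acts on the quotient by $G_r$. Orbits pass from $\{\theta\geq-6\}$ into $U$, and then stay there, in a number of steps that is independent of $\eta$. In $U$ the derivative of $g^t$ is $\mathrm{diag}(G_1,\mu L_s)+o(1)$. So the images of $Q^t$ are graphs over $\R^d$, with slopes bounded independently of $\eta$, and they enter a cone about $\R^d$ that is strictly invariant in $U$. On such graphs, the projection of a vector evolves by $G_1$ up to $o(1)$.

Let $\Lambda^t$ be the maximal invariant set in $U$. The cone about $\R^d$ gives domination at index $d$ and a contracted bottom bundle. Inside the top $d$-dimensional bundle, $\C$ gives domination at index $m$ and an expanded top bundle. The incoming flags lie in these cones, so their iterates converge to the dominating flag. This proves 1) and 2).

\medskip\noindent\textit{Step 4: the loop.}
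Let $t=1$. By (iii), the argument in the second paragraph of Step 3 shows that $G_rV\subset\C$ at every point and for every $r$. The loop in 3) is $o(1)$-close to the path $r\mapsto G_r(\pi\hat P^1)$.

Deform $\pi\hat P^1$ linearly to $V$, through fields $P$ in $\C$. This deformation is constant where $\theta<-22/5$, so $G_1P$ lies in $\C$ throughout. Close up each path $r\mapsto G_rP$ by the segment from $G_1P$ to $P$. This gives a homotopy of loops that ends at a loop contained in $\C$. By convexity, that loop contracts to $V$.
\end{proof}

\section{Removing the fixed points of wrong index}\label{section:main}

The \textit{index} of a zero is the dimension of its unstable manifold.

\begin{proposition}\label{proposition:remove}
Let $f_0$ have a dominated splitting $E_0^u\oplus E_0^c\oplus E_0^s$ on $M$, with dimensions $u$, $c\geq4$, and $s$. Let $Z$ be a vector field as in Theorem~\ref{theorem:dominated}, and let $S$ be the union of the unstable manifolds of its zeros of index less than $u$. Suppose that $f_0$ is the time-one map of $Z$ near the attracting set $S$, and that $E_0^u$ is uniformly expanded on the complement $K$ of the basin of $S$.

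Then $f_0$ is isotopic to a diffeomorphism $f$ that equals $f_0$ near $K$ and has a dominated splitting with the same dimensions, whose top bundle is uniformly expanded on $M$. Its bottom bundle is uniformly contracted on the part of the limit set outside $K$.
\end{proposition}

\begin{proof}
We remove the zeros in $S$ in order of decreasing index. Let $\ZZ$ be the set of zeros that remain at some stage, and let $S_\ZZ$ be the union of their unstable manifolds. The current map $f$ will equal $f_0$ on a trapping neighborhood of $S_\ZZ$.

At a point $x\notin S_\ZZ$ of this neighborhood, call a flag $P\subset Q$ of dimensions $u$ and $u+c$ \textit{admissible} if $Q$ is transverse to $E_0^s$ and
\[
P+T_xW^s(z)=T_xM\qquad\textrm{whenever } x\in W^s(z) \textrm{ and } z\in\ZZ.
\]
Call it \textit{transverse} if $P$ is transverse to $E_0^c\oplus E_0^s$ and $Q$ is transverse to $E_0^s$. Transverse flags are admissible, and at each point they form a contractible set. The induction hypothesis has two parts.
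\begin{enumerate}[(A)]
\item On the complement of the basin of $S_\ZZ$, the map $f$ is dominated at indices $u$ and $u+c$, with the required expansion and contraction.
\item Near $S_\ZZ$, the field of past flags is the beginning of a continuous path $(P^t\subset Q^t)$ of invariant fields of admissible flags that ends at a transverse field.
\end{enumerate}
Both hold for $f_0$, with a constant path. When $\ZZ$ is empty, (A) is the conclusion.

\medskip\noindent\textit{Step 1: the modification.}
Let $z\in\ZZ$ have the largest index $k$, and put $m=u-k$ and $d=m+c$. In linear coordinates $(p,x)\in\R^k\times(\R^d\times\R^s)$ near $z$,
\[
f(p,x)=(L_up,Lx).
\]
Here $L$ is as in Section~\ref{section:sink}, $E_0^u(z)=\R^k\oplus V$, and $E_0^s(z)=\R^s$. Extending the path in (B) through transverse fields, we may assume that its last field is the constant flag $\R^k\oplus V\subset\R^k\oplus\R^d$ on all orbits passing close to $\{p=0\}$.

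Along $\{p=0\}$, admissibility says that $dp(P^t)=\R^k$ and that the flags $(P^t\cap\ker dp)\subset(Q^t\cap\ker dp)$ are regular. Apply Proposition~\ref{proposition:sink} to them. Let $B$ be a compact neighborhood of $0$ that is mapped into itself by all the $g^t_r$, and outside which they equal $L$. Conjugating by a power of $L$, we may assume that $B$ is small.

Use a norm on $\R^k$ that is expanded by $L_u$. Let $r(p)$ be a smooth nonincreasing function of $|p|$, equal to $1$ for $|p|\leq1$ and to $0$ for $|p|\geq2$. Let $\Phi(p,x)=(\lambda(p,x)p,x)$ be a diffeomorphism, with $\lambda\geq1$, whose support is compact and lies over a small neighborhood of $B$. We require that $\lambda$ depend only on $p$ for $x\in B$, and that it equal a large constant $\lambda_0$ for $x\in B$ and $|p|\leq2\|L_u\|$. Define
\[
f^t(p,x)=\Phi\big(L_up,\ g^t_{r(p)}(x)\big).
\]
Insert this map into $M$ after rescaling $p$ by a small factor $\rho$. The new diffeomorphism is the one with $t=0$, and it is isotopic to $f$. The maps with $t>0$ serve only to transport the flags $P^t\subset Q^t$. Orbits that leave the chart along $W^u(z)$ do not return to it.

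\medskip\noindent\textit{Step 2: verification of (A).}
The complement of the basin gains the orbits that meet $\{p=0\}$ in the chart. Their limit set lies in $\{0\}\times\Lambda^0$, where the derivative is $\mathrm{diag}(\lambda_0L_u,Dg^0)$. For large $\lambda_0$ this set is dominated at indices $u$ and $u+c$, with the top bundle expanded and the bottom bundle contracted.

Along $\{p=0\}$ the future planes are those of $g^0$. The past planes project onto $\R^k$ and meet $\ker dp$ in $\hat P^0$ and $\hat Q^0$. So past and future planes are transverse, and Lemma~\ref{lemma:criterion} gives (A).

If $k=0$, no orbit leaves the chart, and (B) is inherited. Assume from now on that $k>0$.

\medskip\noindent\textit{Step 3: the outgoing flags.}
Transport $P^t\subset Q^t$ through the chart by $f^t$, extending it by the past flags on the orbits that come from $\{0\}\times\Lambda^t$. This gives a continuous path of invariant fields near $S_{\ZZ\setminus z}$, which begins at the new past flags. It agrees with the old path on orbits that miss the modification. We show that the other flags are admissible for $\ZZ\setminus z$ when $\rho$ is small.

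In the rescaled coordinates the maps $f^t$ do not depend on $\rho$. As $\rho\to0$, the incoming flags converge, uniformly on compact sets and in $t$, to the sum of $\R^k$ and the regular flags of Step 1. Consider these limiting data. As long as $|p|\leq1$, or the orbit has not yet been mapped out of a point of $B$, the flag is
\[
\R^k\oplus\hat P^t\ \subset\ \R^k\oplus\hat Q^t.
\]
Over $B$ the map preserves the fibers of $p$. It applies some $g^t_r$ with $0<r<1$ at most once along each orbit, because $\lambda_0$ is large, and afterwards it acts on $x$ by $L$. So part 2) of Proposition~\ref{proposition:sink} shows that the outgoing flags satisfy
\begin{equation}\label{equation:out}
dp(P)=\R^k\qquad\textrm{and}\qquad Q\ \textrm{is transverse to}\ \R^s.
\end{equation}
Because the cones near $\Lambda^t$ are strictly invariant, the outgoing flags depend continuously on the incoming ones. Hence, for small $\rho$, the flags leaving the modified region lie in a fixed compact set of flags that satisfy \eqref{equation:out}.

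Return to the original coordinate $p$. On leaving, $P$ contains a graph over $\R^k$ of slope $O(1/\rho)$. The orbit needs $j\geq\frac{10}{11}\log(1/\rho)-O(1)$ further iterates to reach a fixed fundamental domain of $W^u(z)$. Each iterate reduces this slope at rate at least $9/5$, by the condition on the eigenvalues. So the final slope is $O(\rho^{-1}e^{-9j/5})$, which tends to zero. The same estimate, together with the domination of $\R^s$ by $\R^d$, shows that $Q$ tends to $\R^k\oplus\R^d$.

Thus, near a compact part of $W^u(z)$, the plane $Q$ is close to $E_0^u\oplus E_0^c$, and $P$ contains a $k$-plane close to $TW^u(z)$. Such flags are admissible. Indeed, let points $x_i\in W^s(z')$ converge to $x\in W^u(z)$, and let $k$-planes at $x_i$ converge to $T_xW^u(z)$. If $x\in W^s(z'')$, these planes are transverse to $W^s(z'')$ near $x$, by the Morse--Smale condition. Either $z''=z'$, or the inclination lemma \cite{PdM} reproduces the same situation along $W^u(z'')$, which has smaller dimension. So the planes are eventually transverse to $W^s(z')$.

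\medskip\noindent\textit{Step 4: the end of the path.}
It remains to join the new field at $t=1$ to a transverse one. For $t=1$ and small $\rho$, the incoming flags are exactly constant, so the rescaled picture does not depend on $\rho$.

The flags that satisfy \eqref{equation:out} form a bundle over the Grassmannian of $m$-planes in $\R^d$, by the map $P\mapsto\pi(P\cap\ker dp)$, and its fibers are contractible. By Step 3, this projection of the outgoing field is obtained as follows. Take a fundamental domain in $p$ that begins at $|p|=1$. At the image of $(p,x)$, place the member with parameter $r(p)$ of the loop in part 3) of Proposition~\ref{proposition:sink}, and extend by invariance.

Any loop defines an invariant field in this way, since the condition $P_0=L_*P_1$ matches the two ends of the fundamental domain. The constant loop gives $V$. So part 3) provides a homotopy from the outgoing field to the constant flag, through invariant fields that satisfy \eqref{equation:out}, supported in a compact set of orbits. For small $\rho$ the estimates of Step 3 show that this homotopy is admissible. It ends at the old transverse field, extended over $W^u(z)$ by the constant flag, which is transverse there. This proves (B).
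\end{proof}

\begin{theorem:main}
Suppose that $TM$ is a direct sum of subbundles of ranks $s\geq1$, $c\geq4$, and $u\geq1$. Then $M$ supports a partially hyperbolic diffeomorphism, isotopic to the identity, with $\dim E^s=s$, $\dim E^c=c$, and $\dim E^u=u$.
\end{theorem:main}
\begin{proof}
Theorem~\ref{theorem:dominated} gives a field $Z$ whose time-one map $f_0$ has a dominated splitting with dimensions $u$, $c$, $s$. The top bundle is expanded at every zero of index at least $u$. By Lemma~\ref{lemma:criterion}, it is uniformly expanded on the set $K$ of Proposition~\ref{proposition:remove}. That proposition gives a map $f_1$ whose top bundle is uniformly expanded on $M$.

The stable manifolds of the zeros of index greater than $u+c$ lie in $K$, so $f_1=f_0$ near their union. On the rest of the limit set of $f_1$, the bottom bundle is uniformly contracted. Hence Proposition~\ref{proposition:remove} applies to $f_1^{-1}$ and $-Z$, with the roles of $u$ and $s$ exchanged.

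Let $f$ be the inverse of the resulting map. It has a dominated splitting with the required dimensions, and its bottom bundle is uniformly contracted on $M$. Its top bundle is uniformly expanded on both the old and the new parts of the limit set, and hence on $M$ by Lemma~\ref{lemma:criterion}. So $f$ is partially hyperbolic, and it is isotopic to the identity.
\end{proof}

\section{Questions}\label{section:questions}

The four center directions in our construction are the covectors $\omega,\xi_1,\xi_2,\xi_3$ of Section~\ref{section:shears}. Some lower bound on $c$ is necessary, since Theorem~\ref{theorem:main} fails for $s=c=u=1$ by \cite{BI}.

\begin{question}
Does Theorem~\ref{theorem:main} hold for $c=3$, or for $c=2$? In particular, does $S^3\times S^1$ support a partially hyperbolic diffeomorphism?
\end{question}

\begin{question}
Under the hypotheses of Theorem~\ref{theorem:main}, can the diffeomorphism be chosen to be transitive, or strongly partially hyperbolic?
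\end{question}

Our methods give no information about one-dimensional centers, where we expect real obstructions to remain. In particular they do not address the following question.

\begin{question}[Parwani \cite{Parwani}]
Must a closed manifold that supports a partially hyperbolic diffeomorphism with $\dim E^c=\dim E^u=1$ be covered by Euclidean space?
\end{question}

\end{document}
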